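\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem*{conj}{Conjecture}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ga}{\Gamma}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
\numberwithin{equation}{section}

\begin{document}
\title[Derived McKay Correspondence and Small Summands]{The Derived McKay
Correspondence for Orbifold Singularities with Small Summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

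\begin{abstract}
Let $\ga$ be a finite subgroup of $\SL(n,\C)$ and let $Y$ be a projective
crepant resolution of $\C^n/\ga$. The derived McKay conjecture predicts that
the derived category of $Y$ is the $\ga$-equivariant derived category
of~$\C^n$.

The conjecture is proved, in every dimension and for every $Y$, when $\C^n$ is
the sum of one $\ga$-module of dimension at most three and any number of lines
and planes, provided that $\ga$ contains the negation of each of the planes.

If this proviso is dropped, and the first summand is allowed to have dimension
four, the torus-equivariant derived categories are still equivalent. This
applies to all finite subgroups of $\SL(4,\C)$ and to all reducible finite
subgroups of $\SL(5,\C)$.

The proofs remove one summand at a time, by variation of geometric invariant
theory quotients. They do not require $Y$ to be a moduli space.
\end{abstract}
\maketitle
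\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $Q$ be a complex vector space of dimension $n$ and let $\ga\subset\SL(Q)$
be a finite group. The subject of this paper is the relation between the
representation theory of $\ga$ and the crepant resolutions of $X=Q/\ga$.

Throughout, \emph{resolution} means projective crepant resolution. The bounded
derived category of coherent sheaves on $P$ is written $D(P)$, and its
$K$-equivariant version is written $D^K(P)$.

\subsection{Background}

Sardo Infirri~\cite{SI} extended Kronheimer's construction~\cite{Kr} to
$\C^n$, obtaining partial resolutions $X_\zeta\to X$ as moduli spaces of
equivariant commuting matrices. He conjectured that for $n=3$ and generic
$\zeta$ they are crepant resolutions, whose Euler number is the orbifold Euler
number of $X$. Bridgeland, King and Reid~\cite{BKR} proved this for the
$\ga$-Hilbert scheme, and Craw and Ishii~\cite{CI} adapted their argument to
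all generic $\zeta$. The equality of Euler numbers turned out to come from an
equivalence of categories. By~\cite{CI,Ya2}, every resolution in dimension
three is one of the $X_\zeta$.

In higher dimensions these moduli spaces can be singular or discrepant even
when $X$ has a resolution. The equivalence is expected to persist
(see~\cite{Re}).

\begin{conj}[Derived McKay correspondence]
For every resolution $Y\to Q/\ga$ there is an equivalence
$D(Y)\simeq D^\ga(Q)$.
\end{conj}

Three general cases are in the literature: $n\le3$~\cite{BKR,Br}, symplectic
groups~\cite{BK}, and abelian groups~\cite{Ka1}. The criterion of~\cite{BKR}
applies in any dimension, but it needs $Y$ to be a moduli space with
$\dim Y\times_XY\le n+1$. For $n\geq4$ this inequality fails as soon as a
divisor is contracted to a point.

\subsection{Main Results}

The first result contains the three-dimensional case and the abelian case.

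\begin{introthm}[cf.\ Theorem~\ref{thm:main} in the text]\label{thm:A}
Suppose that $Q=U\oplus W_1\oplus\dots\oplus W_s$ as a $\ga$-module, with
$\dim U\le3$ and $\dim W_i\le2$. For each $i$ with $\dim W_i=2$, suppose that
$\ga$ contains the matrix which is $-1$ on $W_i$ and $1$ on the other summands.
Then $D(Y)\simeq D^\ga(Q)$ for every resolution $Y\to Q/\ga$.
\end{introthm}

For instance, the conjecture holds for every finite subgroup of $\SL(n,\C)$
contained in $\GL(3,\C)\times(\C^*)^{n-3}$. For all the groups in
Theorem~\ref{thm:A}, any two resolutions are therefore derived equivalent.

The second result assumes nothing about the elements of $\ga$.

\begin{introthm}[cf.\ Theorem~\ref{thm:main}]\label{thm:B}
Suppose that $Q=U\oplus W_1\oplus\dots\oplus W_s$ as a $\ga$-module, with
$\dim U\le4$ and $\dim W_i\le2$. Let $T$ be the torus of matrices which are
scalar on each summand. Then for every resolution $Y\to Q/\ga$,
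$$D^T(Y)\simeq D^{\ga\times T}(Q).$$
The same holds with $T$ replaced by its finite subgroup generated by $-1$ on
each plane $W_i$ and, if $\dim U=4$, by $\sqrt{-1}$ on $U$.
\end{introthm}

Thus $D^{\C^*}(Y)\simeq D^{\ga\times\C^*}(\C^4)$ for every finite
$\ga\subset\SL(4,\C)$ and every $Y$. Since $5=4+1=3+2$, the theorem also
applies to every reducible finite subgroup of $\SL(5,\C)$.

Theorem~\ref{thm:main} is more general than both statements. It allows several
summands like $U$, including symplectic ones of any dimension, so that it
contains all three of the known cases. Its main ingredient,
Theorem~\ref{thm:remove}, holds for an arbitrary group. That theorem shows that
one-dimensional summands can always be deleted from the conjecture, at the
price of making it equivariant for a larger group.

\subsection{What Remains Open}

The conjecture is not proved here in general, even for $n=4$. The equivalence
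in Theorem~\ref{thm:B} is not shown to commute with twisting by characters of
$T$, so the equivariance cannot simply be forgotten. The simplest cases left
open are sums of two planes, and irreducible subgroups of $\SL(4,\C)$, when the
relevant scalars do not lie in $\ga$.

\subsection{Related Work}

The three known cases are the closest earlier results. The first two are used
below, and the abelian case is recovered. Kawamata's treatment of subgroups of
$\GL(3,\C)$~\cite{Ka2} also passes to the kernel of a character. It resolves the
quotient by that kernel with a Hilbert scheme and continues by toroidal steps,
which produces one particular model. Here $Y$ is given in advance, and the
difficulty is to compare it with any such model. A chain of flops between two
resolutions may pass through singular varieties and have fibres of large
dimension, and then the threefold theorems do not apply.

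\subsection{Methods}

The main tool is the theory of windows, developed by Segal~\cite{Se},
Halpern-Leistner~\cite{HL}, and Ballard, Favero and Katzarkov~\cite{BFK}. It is
a standard device to add one coordinate in order to balance a wall-crossing;
this is how $[\C^n/\mu_n]$ is compared with the canonical bundle of
$\PP^{n-1}$.

Here that device is applied to the unknown resolution $Y$ itself. The group
which scales a summand $W$ acts on $Y$. Nothing is known about its fixed points
except that the weights at each of them add up to $\dim W$, and this is exactly
the balancing condition. The wall-crossing discards the part of $Y$ lying over
$0\in W$. When $W$ is a line, what is left is controlled by a resolution of
lower dimension. When $W$ is a plane, what is left lies over a curve. The
procedure is then repeated near finitely many points of the curve, and the
results are glued.

\subsection{Outline}

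Section~\ref{sec:git} proves the wall-crossing statement and two lemmas on
equivariant categories.

Section~\ref{sec:res} describes resolutions as blow-ups.

Section~\ref{sec:base} gives equivariant forms of the known results in
dimension three and in the symplectic case, and treats dimension four.

Section~\ref{sec:remove} removes lines and planes.

Section~\ref{sec:main} proves the main theorem and gives examples.

\section{Variation of Quotients and Windows}\label{sec:git}

Varieties are complex and quasi-projective. Groups are reductive, but need not
be connected. A \emph{$K$-variety} is a smooth variety with an action of $K$
and a linearised ample line bundle. Derived categories carry their usual dg
enhancements. For a $K$-variety $P$, the category $D^K(P)$ is the category of
perfect complexes on the stack $[P/K]$.

\subsection{The Window Theorem}

Let $\mathbf P$ be a $K\times\C^*$-variety, and write $\lambda$ for the action
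of $\C^*$. Let $Z_1,\dots,Z_m$ be distinct $K$-orbits of components of the
fixed locus $\mathbf P^\lambda$. Put
$$S_i=\{p\in\mathbf P: \lim_{t\to0}\lambda(t)p\in Z_i\}.$$
By~\cite{BB} the $S_i$ are smooth and locally closed. Assume that
$S_1\cup\dots\cup S_i$ is closed for each $i$. Let $\eta_i$ be the absolute
value of the sum of the $\lambda$-weights on the normal bundle of $S_i$
along~$Z_i$.

The following is the case of \cite[Lemma~2.9 and Theorem~2.10]{HL} in which the
destabilising subgroup is central.

\begin{thm}\label{thm:window}
For each $i$ choose a set $J_i$ of $\eta_i$ consecutive integers. Let
$\mathcal W\subset D^{K\times\C^*}(\mathbf P)$ consist of the complexes whose
derived restriction to each $Z_i$ has $\lambda$-weights in $J_i$. Then
restriction is an equivalence
$$\mathcal W\longrightarrow
D^{K\times\C^*}\bigl(\mathbf P\setminus\textstyle\bigcup_iS_i\bigr).$$
\end{thm}

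On replacing $\lambda$ by its inverse, one sees that the same statement holds
for limits as $t\to\infty$.

\subsection{A Balanced Wall-Crossing}

Let $f\colon P\to X$ be an equivariant projective morphism from a
$K\times\C^*$-variety to an affine variety. Assume that:
\begin{enumerate}
\item[(i)] $\lim_{t\to0}\lambda(t)x$ exists for every $x\in X$;
\item[(ii)] there is an integer $d>0$ such that, at every point of $P^\lambda$,
the weights of $\lambda$ on the tangent space add up to $d$.
\end{enumerate}
Condition (ii) holds if $P$ has a nowhere vanishing top form $\omega$ with
$\lambda(t)^*\omega=t^d\omega$.

Put $P^\circ=f^{-1}(X\setminus X^\lambda)$. Let $\C^*$ act on $\A^1$ with weight
$-d$, and let $\mu_d\subset\C^*$ be the group of $d$-th roots of unity. In what
follows $N$ is any $K$-variety, on which $\C^*$ acts trivially.

\begin{prop}\label{prop:wall}
There is an equivalence
$$D^{K\times\mu_d}(P\times N)\simeq
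D^{K\times\C^*}(P^\circ\times\A^1\times N).$$
\end{prop}

\begin{proof}
Embed $P$ equivariantly in $X\times\PP(E)$, where $E$ is a representation of
$K\times\C^*$. For $y=(x,[e])\in P$, let $h_-(y)$ and $h_+(y)$ be the least and
greatest $\lambda$-weights occurring in $e$. The two functions agree on
$P^\lambda$, where they define a locally constant function $h$.

By (i), every $y$ has a limit as $t\to0$, and $h$ takes the value $h_-(y)$
there. As $X$ is affine, $y$ has a limit as $t\to\infty$ exactly when
$x\in X^\lambda$, and then $h$ takes the value $h_+(y)$ at the limit. For each
integer $c$ the sets
$$\{h_-\ge c\},\qquad \{x\in X^\lambda,\ h_+\le c\}$$
are closed in $P$. For a $K$-orbit $F$ of components of $P^\lambda$, let $S_F^0$
and $S_F^\infty$ be the sets attracted to $F$ as $t\to0$ and as $t\to\infty$.
The $S_F^0$, ordered by decreasing $h$, therefore satisfy the closure condition
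of Theorem~\ref{thm:window}. So do the $S_F^\infty$, ordered by increasing $h$.

Now take $\mathbf P=P\times\A^1\times N$. Its fixed locus is the union of the
sets $Z_F=F\times\{0\}\times N$. The sets attracted to $Z_F$ in the two
directions are
$$S_F^0\times\{0\}\times N
\quad\text{and}\quad S_F^\infty\times\A^1\times N.$$
The complement of all the strata of the first kind is
$P\times(\A^1\setminus0)\times N$. For the second kind it is
$P^\circ\times\A^1\times N$.

Let $p_F$ be the sum of the positive weights on the tangent space to $P$ along
$F$, and let $-q_F$ be the sum of the negative ones. The integer $\eta$ for the
first stratum is $q_F+d$, and for the second it is $p_F$. These are equal
by~(ii). So one subcategory $\mathcal W$ restricts by equivalences to both
complements. Finally,
$[(P\times(\A^1\setminus0))/\C^*]=[P/\mu_d]$, compatibly with $K$.
\end{proof}

A local form is needed when $d=1$. By (i), the formula
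$\pi(y,u)=\lambda(u)f(y)$ defines a $\C^*$-invariant morphism
$\pi\colon P\times\A^1\to X$. It makes both
$$\cY=[(P\times N)/K]\quad\text{and}\quad
\cY'=[(P^\circ\times\A^1\times N)/(K\times\C^*)]$$
into stacks over $[X/K]$. The map $(y,u)\mapsto\lambda(u)y$ identifies them
over $X\setminus X^\lambda$.

\begin{prop}\label{prop:local}
Let $d=1$ and let $\Omega\subset X$ be a $K$-stable open set containing
$X^\lambda$. Then there is an equivalence
$D(\cY|_\Omega)\simeq D(\cY'|_\Omega)$ which commutes with restriction to
$\Omega\setminus X^\lambda$.
\end{prop}

\begin{proof}
The union of the strata of both kinds is $\pi^{-1}(X^\lambda)\times N$. The
preceding proof can therefore be carried out in
$\mathbf P=\pi^{-1}(\Omega)\times N$. The two equivalences from $\mathcal W$ are
restrictions to open substacks of $[\mathbf P/(K\times\C^*)]$. Both substacks
contain the whole preimage of $\Omega\setminus X^\lambda$, which gives the
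compatibility.
\end{proof}

\subsection{Two Lemmas on Equivariant Categories}

\begin{lemma}\label{lem:kernel}
Let $\ga$ be a finite normal subgroup of $G$, and put $K=G/\ga$. Let $Y$ be a
$K$-variety and $M$ a $G$-variety. Let $\cP$ be a $G$-equivariant coherent sheaf
on $Y\times M$ whose support is proper over both factors. If the integral
functor $D(Y)\to D^\ga(M)$ with kernel $\cP$ is an equivalence, then
$$D^K(Y\times N)\simeq D^G(M\times N)$$
for every $K$-variety $N$.
\end{lemma}

\begin{proof}
The stacks $[(Y\times N)/K]$ and $[(M\times N)/G]$ are smooth over $[N/K]$, and
$\cP$ defines a relative integral functor between them. By duality its right
adjoint is the relative integral functor given by the dual kernel, twisted by a
relative canonical bundle and shifted. The two functors, the unit and the
counit all commute with flat base change. Invertibility of the unit and counit
can thus be tested after the faithfully flat base change $N\to[N/K]$. There
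they are invertible on external tensor products, by hypothesis, and these
generate the categories.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $P$ be a $K$-variety whose generic stabiliser is a finite central subgroup
$Z\subset K$. Then $D^K(P)$ is a finite orthogonal sum of indecomposable
categories. If $P'$ is a $K'$-variety of the same kind and
$D^K(P)^{\oplus m}\simeq D^{K'}(P')^{\oplus m}$ for some $m\geq1$, then
$D^K(P)\simeq D^{K'}(P')$.
\end{lemma}

\begin{proof}
Decompose the category according to the characters of $Z$. Suppose that one
piece splits orthogonally into two non-zero parts. Vector bundles generate, so
the two parts contain non-zero vector bundles $E$ and $F$ respectively.

Since $K/Z$ acts generically freely, there is a non-zero equivariant rational
map from $E$ to $F$. It is regular on an equivariant subsheaf of $E$ of full
rank. Some indecomposable summand of this subsheaf has non-zero maps to both
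$E$ and $F$. That summand lies in one of the two parts, which is a
contradiction.

An orthogonal decomposition into indecomposable categories is unique, and the
second assertion follows by counting summands.
\end{proof}

\section{Resolutions as Blow-ups}\label{sec:res}

This section shows that resolutions inherit torus actions and product
structures from the singularity.

\subsection{Valuation Ideals}

Let $X$ be the quotient of a smooth variety by a finite group which acts
faithfully and preserves a nowhere vanishing top form. Then $X$ is
$\Q$-factorial and has canonical singularities. There are finitely many crepant
exceptional divisors $E_1,\dots,E_m$ over $X$. They are precisely the
exceptional divisors of any resolution. For a vector $a$ of non-negative
integers, let $I(a)\subset\cO_X$ be the ideal of functions which vanish to
order at least $a_i$ along each $E_i$.

\begin{lemma}\label{lem:ideal}
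Every resolution $f\colon Y\to X$ is the blow-up of some $I(a)$, with
$-\sum a_iE_i$ relatively ample on $Y$. If $f$ is equivariant for a group $K$,
then $a$ can be chosen $K$-invariant. Every torus action on $X$ preserves all
the ideals $I(a)$, and so lifts uniquely to $Y$.
\end{lemma}

\begin{proof}
If $A$ is relatively ample, so is the exceptional $\Q$-divisor $A-f^*f_*A$. Its
coefficients are non-positive by the negativity lemma. Take the sum of its
finitely many $K$-translates, and pass to a multiple $-\sum a_iE_i$ whose
section algebra $\bigoplus_kI(ka)$ is generated in degree one. Then
$Y=\Proj\bigoplus_kI(ka)$ is the blow-up of $I(a)$. A torus, being a divisible
group, acts trivially on the finite set $\{E_i\}$.
\end{proof}

\subsection{Products and General Fibres}

\begin{lemma}\label{lem:product}
Let $X_1$ and $X_2$ be quotients as above, and let $B$ be a smooth variety.
\begin{enumerate}
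\item Every resolution of $X_1\times B$ has the form $Y_1\times B$.
\item Every resolution of $X_1\times X_2$ has the form $Y_1\times Y_2$.
\end{enumerate}
Here $Y_i$ denotes a resolution of $X_i$.
\end{lemma}

\begin{proof}
(1) The question is local on $B$, so one can assume that $B$ has trivial
canonical bundle. By generic smoothness and adjunction, the fibre $Y_1$ over a
general point of $B$ is a resolution of $X_1$. Then $Y_1\times B$ is a
resolution of $X_1\times B$. So every crepant divisor over $X_1\times B$ is a
product with $B$, and every $I(a)$ is pulled back from $X_1$. Apply
Lemma~\ref{lem:ideal}.

(2) Let $Y$ be the given resolution. Applying (1) over the smooth locus of each
factor gives $Y_1$ and $Y_2$. The resolutions $Y$ and $Y_1\times Y_2$ have the
same exceptional divisors. If $-\sum a_iE_i$ is relatively ample on $Y$, then
its restrictions to $Y_1$ and $Y_2$ are relatively ample. It is therefore
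relatively ample on $Y_1\times Y_2$, and both resolutions equal
$\Proj\bigoplus_kI(ka)$.
\end{proof}

The following notation is used in Sections~\ref{sec:base}
and~\ref{sec:remove}. A group $G$ acts linearly on $Q$. It has a finite normal
subgroup $\ga$ which acts faithfully and with determinant one. The quotient
$K=G/\ga$ acts on $X=Q/\ga$, the resolution $Y\to X$ is $K$-equivariant, and
$N$ is an arbitrary $K$-variety.

Suppose that $Q=Q'\oplus W$ as a $G$-module. Let $\ga'\subset\ga$ be the
subgroup acting trivially on $W$. It is normal in $G$ and embeds in $\SL(Q')$.
Put $X'=Q'/\ga'$, and let $B\subset W$ be the open set on which $\ga/\ga'$ acts
freely. The map $X'\times B\to X$ is \'etale, so $Y$ pulls back to a resolution
of $X'\times B$. Lemma~\ref{lem:product} gives a resolution $Y'\to X'$ with
\begin{equation}\label{eq:fibre}
Y|_{(Q'\times B)/\ga}=(Y'\times B)/(\ga/\ga').
\end{equation}
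The ideal defining $Y'\times B$ is $G$-invariant, so $Y'$ is
$G/\ga'$-equivariant. Call $Y'$ the \emph{general fibre} of $Y$ over $W$.

\section{Summands of Small Dimension and Symplectic Summands}\label{sec:base}

The known cases of the conjecture are needed in a form which is equivariant for
$G$. This section establishes that form, and deduces a statement in dimension
four.

\subsection{Three Transverse Dimensions}

Two results are used. The first is \cite[Theorem~1.1]{BKR}. Let $M$ be a smooth
variety of dimension $n$ with a faithful action of $\ga$ preserving a nowhere
vanishing top form. Let $Y_0$ be the component of the $\ga$-Hilbert scheme of
$M$ containing the free orbits. If $\dim Y_0\times_{M/\ga}Y_0\le n+1$, then
$Y_0$ is a resolution of $M/\ga$, and the structure sheaf of the universal
subscheme is the kernel of an equivalence $D(Y_0)\simeq D^\ga(M)$.

The second concerns flops. Let $Y_-\to X_0$ be a small projective crepant
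contraction of a smooth threefold, and let $-\Delta$ be a relatively ample
divisor. Then the $\Delta$-flop $Y_+\to X_0$ is smooth~\cite{Ko}, and
$\cO_{Y_-\times_{X_0}Y_+}$ is the kernel of an equivalence
$D(Y_-)\simeq D(Y_+)$. This is due to Bridgeland and Chen~\cite{Br,Ch}; for the
quasi-projective case see~\cite{VdB,BoBo}.

\begin{prop}\label{prop:three}
Let $M=Q$ if $n\le3$, and let $M=Q\setminus0$ if $n=4$. For every
$K$-equivariant resolution $Y\to M/\ga$,
$$D^K(Y\times N)\simeq D^G(M\times N).$$
\end{prop}

\begin{proof}
The bound on the fibre product holds for $n\le3$ because the exceptional locus
of $Y_0$ has dimension at most $n-1$. For $n=4$, the scalars act on $M/\ga$
without fixed points and preserve the exceptional locus. The fibres therefore
have dimension at most two, and the fibre product has dimension at most five.
The universal subscheme is $G$-invariant, so Lemma~\ref{lem:kernel} proves the
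proposition for $Y_0$. If $n\le2$, then $Y=Y_0$.

Otherwise choose $K$-invariant exceptional divisors $A_0$ and $A_1$ which are
relatively ample on $Y_0$ and $Y$ respectively. For rational $t\in[0,1]$, put
$A_t=(1-t)A_0+tA_1$ and let $Y_t$ be the relative $\Proj$ of its section
algebra. By~\cite{BCHM} these algebras are finitely generated. Moreover $Y_t$
is locally constant outside finitely many rational values $\tau\in(0,1)$, and
at each of these there are morphisms
$$Y_-=Y_{\tau-\epsilon}\longrightarrow Y_\tau\longleftarrow
Y_{\tau+\epsilon}=Y_+.$$
The section algebras consist of ideals $I(a)$ with $a$ invariant. So the whole
diagram is equivariant for $K$ and for the scalars.

For $t<1$, the divisor $A_t$ on $Y_0$ is the sum of an ample divisor and a
movable one. Hence all the $Y_t$ are isomorphic in codimension one. Put
$\Delta=A_1-A_0$. Since $A_\tau$ descends to $Y_\tau$, the divisor $\pm\Delta$
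on $Y_\pm$ is ample over $Y_\tau$. Thus $Y_+$ is the $\Delta$-flop of $Y_-$.

Suppose inductively that $Y_-$ is smooth. If $n=3$, then $Y_+$ is smooth and
$\cO_{Y_-\times_{Y_\tau}Y_+}$ gives an equivalence. If $n=4$, cover $M/\ga$ by
the open sets $\{h\ne0\}$, where $h$ is a homogeneous invariant of positive
degree. The action map
$$\C^*\times\{h=1\}\longrightarrow\{h\ne0\}$$
is a finite \'etale cover, over which the diagram becomes the product of $\C^*$
with a threefold flop. Smoothness can be checked on an \'etale cover of the
base, and so can invertibility of the unit and counit. The same conclusion
therefore holds.

The kernel is $K$-equivariant, so Lemma~\ref{lem:kernel}, with trivial finite
group, gives $D^K(Y_-\times N)\simeq D^K(Y_+\times N)$. Compose these
equivalences.
\end{proof}

\subsection{Dimension Four}

\begin{prop}\label{prop:four}
If $n=4$ and $\mu_4$ acts on $Q$ by scalars, then
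$$D^{K\times\mu_4}(Y\times N)\simeq D^{G\times\mu_4}(Q\times N).$$
\end{prop}

\begin{proof}
The scaling action lifts to $Y$ by Lemma~\ref{lem:ideal}. It has weight four on
the volume forms of $Y$ and of $Q$. Let $Y^\circ$ be the part of $Y$ lying over
$(Q\setminus0)/\ga$. Then
\begin{align*}
D^{K\times\mu_4}(Y\times N)
&\simeq D^{K\times\C^*}(Y^\circ\times\A^1\times N)\\
&\simeq D^{G\times\C^*}((Q\setminus0)\times\A^1\times N)\\
&\simeq D^{G\times\mu_4}(Q\times N).
\end{align*}
The first and last steps are Proposition~\ref{prop:wall}, for $P=Y$ and for
$P=Q$. The middle step is Proposition~\ref{prop:three}, for the group
$G\times\C^*$ and the variety $\A^1\times N$.
\end{proof}

\subsection{The Symplectic Case}

Suppose that $\ga$ preserves a symplectic form on $Q$. Bezrukavnikov and
Kaledin~\cite{BK} construct a \emph{Procesi bundle} on $Y$ (see
also~\cite{Lo}). This is a vector bundle $\cP$, equivariant for the scalars,
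with a graded $\C[Q]^\ga$-algebra isomorphism
$\End\cP\cong\C[Q]\rtimes\ga$. The derived global sections of $\cP\otimes-$
give an equivalence $D(Y)\simeq D^\ga(Q)$.

\begin{prop}\label{prop:symp}
If $\ga$ is symplectic and $G$ acts on $Q$ through the subgroup
$\ga\cdot\C^*\subset\GL(Q)$, then $D^K(Y\times N)\simeq D^G(Q\times N)$.
\end{prop}

\begin{proof}
Regard $\cP$ as a $\ga\times\C^*$-equivariant sheaf on $Y\times Q$, supported on
$Y\times_XQ$. The kernel of $\ga\times\C^*\to\ga\cdot\C^*$ is either trivial or
generated by $(-1,-1)$. In the second case, the generator acts on $\cP$ by an
involution in the centre $\C[Q]^\ga$ of $\End\cP$, that is, by a sign. A twist
by a character of $\C^*$ removes the sign. So $\cP$ is equivariant for
$\ga\cdot\C^*$, hence for $G$, and Lemma~\ref{lem:kernel} applies.
\end{proof}

\section{Removing Lines and Planes}\label{sec:remove}

Let $Q=Q'\oplus W$, and let $\ga'$ and $Y'$ be as in~\eqref{eq:fibre}. No
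assumption is made on $Q'$. The aim is to replace $Y$ by the orbifold
$[(Y'\times W)/(\ga/\ga')]$.

\begin{thm}\label{thm:remove}
Suppose that $d=\dim W$ is $1$ or $2$, and that the image of $G$ in $\PGL(W)$
is finite. Let $\mu_d$ act by scalars on $W$ and trivially on $Q'$. Then
$$D^{K\times\mu_d}(Y\times N)\simeq
D^{(G/\ga')\times\mu_d}(Y'\times W\times N).$$
\end{thm}

Write $W^\circ=W\setminus0$, and let $Y^\circ$ be the part of $Y$ lying over
$(Q'\times W^\circ)/\ga$. The theorem will be deduced from the following
statement, which involves no scalars.

\begin{prop}\label{prop:punctured}
Under the same hypotheses,
$$D^K(Y^\circ\times N)\simeq D^{G/\ga'}(Y'\times W^\circ\times N).$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Let $\C^*$ scale $W$. This action lifts to $Y$, and it has weight $d$ on the
volume forms of both $Y$ and $Y'\times W$. Its fixed locus in $X$ is the image
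of $Q'$. Hence
\begin{align*}
D^{K\times\mu_d}(Y\times N)
&\simeq D^{K\times\C^*}(Y^\circ\times\A^1\times N)\\
&\simeq D^{(G/\ga')\times\C^*}(Y'\times W^\circ\times\A^1\times N)\\
&\simeq D^{(G/\ga')\times\mu_d}(Y'\times W\times N).
\end{align*}
The first and last steps are Proposition~\ref{prop:wall}, for $Y\to X$ and for
$Y'\times W\to X'\times W$. The middle step is
Proposition~\ref{prop:punctured}, for the group $G\times\C^*$ and the variety
$\A^1\times N$.
\end{proof}

If $W$ is a line, then $\ga/\ga'$ acts freely on $W^\circ$. By~\eqref{eq:fibre},
the two stacks in Proposition~\ref{prop:punctured} are then isomorphic. The rest
of the section proves the proposition when $W$ is a plane.

\subsection{A Cover of the Base Curve}

Let $\bar G$ be the image of $G$ in $\PGL(W)$. The stacks
$$\cY=[(Y^\circ\times N)/K],\qquad
\cY'=[(Y'\times W^\circ\times N)/(G/\ga')]$$
both map to the curve $C=\PP(W)/\bar G$. Let $\Sigma\subset\PP(W)$ be the finite
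set of points with non-trivial stabiliser in $\bar G$. Let $C_0\subset C$ be the
complement of its image.

An element of $\ga$ which fixes a vector $w\neq0$ with $[w]\notin\Sigma$ acts on
$W$ as a scalar, and so belongs to $\ga'$. Thus~\eqref{eq:fibre} gives an
identification
\begin{equation}\label{eq:generic}
\cY|_{C_0}=\cY'|_{C_0}.
\end{equation}

Fix a line $\ell\in\Sigma$. Let $G_\ell$ be its stabiliser in $G$, and put
$\ga_\ell=\ga\cap G_\ell$ and $K_\ell=G_\ell/\ga_\ell$. Choose a $G_\ell$-stable
complement $\ell'$ to $\ell$. It also belongs to $\Sigma$. Define
$$A=(\PP(W)\setminus\Sigma)\cup\{\ell\},\qquad C_\ell=A/G_\ell,\qquad
W_\ell=(\ell\setminus0)\times\ell'.$$
The preimage $W_A$ of $A$ in $W^\circ$ is an open subset of $W_\ell$.

Every point of $A$ has the same stabiliser in $G$ as in $G_\ell$. It follows
that $C_\ell\to C$ is \'etale and that
$$\PP(W)\times_CC_\ell=G\times^{G_\ell}A.$$
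Exactly one point $c_\ell$ of $C_\ell$ maps outside $C_0$, namely the image of
$\ell$. Put
$$X_\ell=(Q'\times W_\ell)/\ga_\ell,\qquad
\Omega=(Q'\times W_A)/\ga_\ell.$$
Then $X_\ell$ is affine, $\Omega$ is open in it, and $\Omega\to X$ is \'etale.
Writing $Y_\Omega=Y\times_X\Omega$, one obtains
\begin{equation}\label{eq:charts}
\begin{aligned}
\cY\times_CC_\ell&=[(Y_\Omega\times N)/K_\ell],\\
\cY'\times_CC_\ell&=[(Y'\times W_A\times N)/(G_\ell/\ga')].
\end{aligned}
\end{equation}

\subsection{The Local Equivalence}

Let $\nu$ be the action of $\C^*$ on $X_\ell$ which scales $\ell'$. It commutes
with $K_\ell$, and has weight one on the volume form. Every point has a limit as
$t\to0$. The fixed locus $X_\ell^\nu$ is the image of
$Q'\times(\ell\setminus0)$. It lies in $\Omega$, where it is the preimage of
$c_\ell$.

The action $\nu$ need not come from an action on $X$, and it does not preserve
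$\Omega$. The first step is therefore to extend $Y_\Omega$ over $X_\ell$.

The centre of each crepant divisor over $X_\ell$ is closed and $\nu$-stable, so
it meets $X_\ell^\nu$. Hence $X_\ell$ and $\Omega$ have the same crepant
divisors. By Lemma~\ref{lem:ideal}, $Y_\Omega$ is the blow-up of an ideal $I(a)$
with $a$ invariant under $K_\ell$. Let $Y_\ell$ be the blow-up of the ideal
$I(a)$ on $X_\ell$. It is equivariant for $K_\ell$ and $\nu$, and it restricts to
$Y_\Omega$. The $\nu$-translates of $\Omega$ cover $X_\ell$, so $Y_\ell$ is
smooth and crepant.

Proposition~\ref{prop:local} now applies to $Y_\ell\to X_\ell$ and $\Omega$. One
of its two stacks is $\cY\times_CC_\ell$. To identify the other, note that
$\ga_\ell/\ga'$ acts freely on $(\ell\setminus0)\times(\ell'\setminus0)$.
Lemma~\ref{lem:product} gives
$$Y_\ell^\circ=
\bigl(Y'\times(\ell\setminus0)\times(\ell'\setminus0)\bigr)/(\ga_\ell/\ga').$$
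The first factor is the same $Y'$ as before, because $Y_\ell$ is the pull-back
of $Y$ over $\Omega$. The map
$$(\ell\setminus0)\times(\ell'\setminus0)\times\A^1\longrightarrow W_\ell,
\qquad(w,w',u)\longmapsto(w,uw')$$
is a $G_\ell$-equivariant principal $\C^*$-bundle. Consequently
$$[(Y_\ell^\circ\times\A^1\times N)/(K_\ell\times\C^*)]
=[(Y'\times W_\ell\times N)/(G_\ell/\ga')],$$
and $\pi$ becomes the natural map to $X_\ell$. By~\eqref{eq:charts}, the part of
this stack over $\Omega$ is $\cY'\times_CC_\ell$. Thus there is an equivalence
\begin{equation}\label{eq:localeq}
D(\cY\times_CC_\ell)\simeq D(\cY'\times_CC_\ell)
\end{equation}
which commutes with restriction to $C_\ell\setminus\{c_\ell\}$.

Over $C_\ell\setminus\{c_\ell\}$ the two stacks are identified by
$(y,u)\mapsto\nu(u)y$. In the coordinates above this map is again
$(w,w',u)\mapsto(w,uw')$, and it is the identity on $Y'$ and on $N$. So the
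identification is the pull-back of~\eqref{eq:generic}.

\subsection{Gluing}

Let $C_1$ be the disjoint union of the $C_\ell$, with one $\ell$ from each
$\bar G$-orbit in $\Sigma$. The map $C_1\to C$ is \'etale, and is an isomorphism
over the finite set $C\setminus C_0$. Put $C_{01}=C_0\times_CC_1$. Perfect
complexes satisfy \'etale descent, and hence excision for such a square
(see~\cite{HR}). This means that $D(\cY)$ is the homotopy fibre product of dg
categories
$$D(\cY\times_CC_0)\times_{D(\cY\times_CC_{01})}D(\cY\times_CC_1),$$
and likewise for $\cY'$. By~\eqref{eq:generic} and~\eqref{eq:localeq}, the two
diagrams are equivalent. Hence $D(\cY)\simeq D(\cY')$, which proves
Proposition~\ref{prop:punctured}.\qed

\section{The Correspondence}\label{sec:main}

\subsection{Statement and Proof}

Let $\ga\subset\SL(Q)$ be finite, and fix a decomposition into $\ga$-modules
$$Q=W_1\oplus\dots\oplus W_s\oplus U_1\oplus\dots\oplus U_r,
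\qquad\dim W_i\le2.$$
Let $H\subset\ga$ be the subgroup acting trivially on all the $W_i$, and let
$H_j$ be its image in $\GL(U_j)$. Assume that $H_j\subset\SL(U_j)$ for every
$j$; this is automatic if $r=1$. Assume also that each $U_j$ is assigned one of
the following types:
\begin{enumerate}
\item[(a)] $\dim U_j\le3$;
\item[(b)] $\dim U_j=4$;
\item[(c)] $H_j$ preserves a symplectic form, and $\ga$ acts on $U_j$ through
$H_j\cdot\C^*$.
\end{enumerate}
Let $T$ be the torus of matrices which are scalar on each summand. Let
$\mu\subset T$ be the product of a copy of $\mu_2$ for each plane $W_i$ and a
copy of $\mu_4$ for each $U_j$ of type~(b).

\begin{thm}\label{thm:main}
For every resolution $Y\to Q/\ga$ the following hold.
\begin{enumerate}
\item $D^\mu(Y)\simeq D^{\ga\times\mu}(Q)$.
\item $D^T(Y)\simeq D^{\ga\times T}(Q)$.
\item If $\mu\subset\ga$, then $D(Y)\simeq D^\ga(Q)$.
\end{enumerate}
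\end{thm}

\begin{proof}
Let $S$ be either $T$ or the trivial group. The main step is to show that
\begin{equation}\label{eq:main}
D^{S\times\mu}(Y)\simeq D^{\ga\times S\times\mu}(Q).
\end{equation}

Rename the summands $Q_1,\dots,Q_m$, keeping their order. Let $\ga_k$ be the
subgroup of $\ga$ acting trivially on $Q_1,\dots,Q_k$. Put $Y_0=Y$, and let
$Y_k$ be the general fibre of $Y_{k-1}$ over $Q_k$. This is a resolution of
$(Q_{k+1}\oplus\dots\oplus Q_m)/\ga_k$, equivariant for
$(\ga/\ga_k)\times T$. Define
$$\mathcal D_k=D^{(\ga/\ga_k)\times S\times\mu}
(Y_k\times Q_1\times\dots\times Q_k).$$
Then $\mathcal D_0$ and $\mathcal D_m$ are the two sides of~\eqref{eq:main}.

To compare $\mathcal D_{k-1}$ with $\mathcal D_k$, write $\mu=\mu'\times\mu''$,
where $\mu''$ is the factor, possibly trivial, which belongs to $Q_k$. Put
$$G=\ga\times S\times\mu',\qquad N=Q_1\times\dots\times Q_{k-1}.$$

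If $k\le s$, apply Theorem~\ref{thm:remove} to the action of $G$ on
$Q_k\oplus\dots\oplus Q_m$, with normal subgroup $\ga_{k-1}$ and with $W=Q_k$.
It gives $\mathcal D_{k-1}\simeq\mathcal D_k$.

After these steps the group $\ga_s=H$ remains, and its quotient singularity has
the resolution $Y_s$. By \cite[Theorem~1.1]{Ya1}, a group whose quotient has a
crepant resolution is generated by its elements of age one. (The age of a
matrix with eigenvalues $e^{2\pi i\alpha_l}$, $0\le\alpha_l<1$, is
$\sum\alpha_l$.) The age of an element of $H$ is the sum of its ages on the
$U_j$, and these are non-negative integers. An element of age one therefore
acts non-trivially on just one $U_j$. Hence $H=\prod_jH_j$.

Now let $k=s+j$. By Lemma~\ref{lem:product}, $Y_{k-1}=Y(j)\times Y_k$, where
$Y(j)$ is a resolution of $U_j/H_j$. Both factors are equivariant. The group
$G/\ga_k$ acts on $U_j$, and contains $H_j=\ga_{k-1}/\ga_k$ as a normal
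subgroup. Apply Proposition~\ref{prop:three}, \ref{prop:four}
or~\ref{prop:symp}, according to the type of $U_j$, with $Y_k\times N$ as the
auxiliary variety. This gives $\mathcal D_{k-1}\simeq\mathcal D_k$, and
completes the proof of~\eqref{eq:main}.

Statement (1) is the case where $S$ is trivial.

For (2), take $S=T$. The automorphism $(t,z)\mapsto(tz,z)$ of $T\times\mu$ turns
the action of the second factor into the trivial action. So~\eqref{eq:main}
reads
$$D^T(Y)^{\oplus|\mu|}\simeq D^{\ga\times T}(Q)^{\oplus|\mu|}.$$
On each side the generic stabiliser is the kernel of the action. It is central,
and isomorphic to the finite group $\ga\cap T$. Lemma~\ref{lem:blocks} cancels
the multiplicities.

For (3), the group $\mu$ is central in $\ga$ and acts trivially on $Y$. The
same change of variables in $\ga\times\mu$ turns (1) into
$D(Y)^{\oplus|\mu|}\simeq D^\ga(Q)^{\oplus|\mu|}$. Apply Lemma~\ref{lem:blocks}
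again.
\end{proof}

Theorems~\ref{thm:A} and~\ref{thm:B} are the cases with $r\le1$ and $U_1$ of
type (a) or (b).

\subsection{Example}

The hypotheses of Theorem~\ref{thm:A} are met, in every dimension $n\geq3$, by
groups which have resolutions and are neither abelian nor symplectic.

Take $k\ge1$ and $l\geq0$ with $k+l\ge2$. For $1\le i\le k$, let $R_i$ be the
dihedral reflection group of order $2m_i$ acting on a plane $W_i$, where
$m_i\ge4$ is even. Let $\ga$ be the subgroup of determinant one in
$$R_1\times\dots\times R_k\times\{\pm1\}^l\subset\GL(2k+l,\C).$$
It contains the negation of each $W_i$. The module $W_1$ is irreducible and
orthogonal, and occurs with multiplicity one. So $\ga$ is not abelian and
preserves no symplectic form.

To see that a resolution exists, let $S_i$ be the minimal resolution of the
quotient of $W_i$ by the rotations in $R_i$. The reflections induce an
involution of $S_i$ which negates the volume form. Its fixed locus is therefore
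a smooth curve.

Suppose that two smooth varieties have involutions which negate their volume
forms and have smooth divisors as fixed loci. The quotient of their product by
the diagonal involution has transverse $A_1$ singularities. One blow-up resolves
it crepantly, and the result has an involution of the same kind. This is the
construction of Cynk and Hulek~\cite{CH}. Applying it repeatedly to
$S_1,\dots,S_k$ and to $l$ copies of $\C$ gives a resolution of
$\C^{2k+l}/\ga$.

Theorem~\ref{thm:A} shows that this resolution, and every other projective
crepant resolution of the same singularity, has derived category
$D^\ga(\C^{2k+l})$.

\end{document}
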